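\documentclass[preprint]{elsarticle}
\usepackage{amsthm,amsmath,amssymb,graphicx}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Pe}{\mathbf{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Real}{\mathbb{R}}
\newcommand{\Rs}{\mathcal{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Sum}{\textsc{Sum}}

\begin{document}
\title{Lower Bounds for Orthogonal Range Sums in Linear Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask how many stored values must be combined to obtain the total weight of
the points in a $d$-dimensional box, when $O(n)$ values are stored for $n$
points. Without subtraction we show that the answer is $\Theta(\log^{2d-2}n)$,
so a range tree with sampled partial sums is optimal. The previous lower bound
was $\Omega((\log n\log\log n)^{d-1})$. With subtraction we prove a lower bound
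of $\Omega((\log n/\log\log n)^{d-1})$, for arbitrary preprocessing and integer
query coefficients of polylogarithmic magnitude. No static bound growing with
$d$ was known in that model. We also obtain tight query bounds for larger
structures that store sums over boxes, and for oblivious dynamic structures.
\end{abstract}
\maketitle

\section{Introduction}

A table with $d$ numeric attributes and one measure, such as a price, is a set
of $n$ weighted points in $d$ dimensions. The basic aggregate on such data is
the {\em range sum}, the total weight of the points in an axis-parallel box.
Averages and variances reduce to a constant number of these sums. An index for
a large table should take about as much room as the table itself, so one wants
to know the cost of a range sum when only $O(n)$ values can be stored.
Throughout the paper $d\ge 2$ is a constant.

The classical solution starts from a range tree \cite{Ben80}, which splits a box
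into $O(\log^{d-1}n)$ intervals of lists of total length $O(n\log^{d-1}n)$.
To save space, partial sums are kept only for blocks of entries, and the
leftover weights are added one by one. With $S\le n$ sums stored besides the
weights, a query then takes $O((n/S)\log^{2d-2}n)$ arithmetic operations. In
the plane, sampling of this kind underlies the linear-space structure of
Chazelle \cite{Cha88} and the succinct structures that Navarro, Nekrich and
Russo \cite{NNR13} build on wavelet trees. The latter authors leave open the
lower bounds for such data-analysis queries. We prove them for sums, in the two
arithmetic models of range searching. These models charge for the stored values
that a query combines, and not for locating them.

The {\em semigroup model} allows only additions. Yao \cite{Yao82} settled the
one-dimensional case. Chazelle \cite{Cha90} proved that $m$ stored values
require query time $\Omega((\log n/\log(2m/n))^{d-1})$, which for dominance
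queries is tight when $m\ge n\log^c n$ with $c>d-1$. For small space the best
result is by Afshani \cite{Afs19}, who proved
$\Omega((n/S)(\log n\log\log n)^{d-1})$. With linear space this is about the
square root of the upper bound, and the gap was open even in the plane. Both
lower bounds hold for idempotent operations such as the maximum, and Afshani
proposed the study of non-idempotent semigroups as one way to close the gap.

We close it in Section~\ref{sec:semigroup}, for linear space and for
$n^{\Omega(1)}\le S\le n$. Any structure that is correct for the addition of
nonnegative integers needs time $\Omega((n/S)\log^{2d-2}n)$ in this range.

Much less is known in the {\em group model}, which also allows subtraction. A
stored value may now involve points far outside the query, so the covering
arguments used for semigroups fail. P\u{a}tra\c{s}cu \cite{Pat07} proved that
planar range sums need time $\Omega(\log n/\log\log n)$ within
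$n\,\mathrm{polylog}(n)$ space. Golovnev {\em et al.}~\cite{GPRW20} obtained a
polynomial bound for linear space, on a specially built family of convex
polygons with many sides. For boxes we know of no super-logarithmic static
bound, in any fixed dimension.

In Section~\ref{sec:group} we show that linear space forces time
$\Omega((\log n/\log\log n)^{d-1})$ in the group model. Thus every dimension
costs almost a logarithmic factor even with subtraction. The point set is
explicit, the stored values may be arbitrary functions of the weights, and the
weights may be integers or machine words. Two restrictions apply. The bound
weakens as the space grows, and becomes trivial at $n\log n/\log\log n$ values.
It also depends logarithmically on the largest integer coefficient used by a
query. Removing this dependence appears hard: Dvir, Golovnev and Weinstein
\cite{DGW19} showed that an $\omega(\log^2 n)$ bound for arbitrary coefficients
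would give new constructions of rigid matrices.

Section~\ref{sec:larger} removes the first restriction for structures whose
stored values are sums over boxes, as in range trees. It also treats dynamic
structures. For these P\u{a}tra\c{s}cu \cite{Pat07} proved
$\Omega((\log n/\log\log n)^2)$ in the plane. For oblivious structures with
constant coefficients, Larsen's discrepancy method \cite{Lar14} leads to
$t_u\,t=\Omega(\log^{2d}n)$ \cite{MNT20,Nik17}, where $t_u$ and $t$ are the
update and query times. That product says nothing once $t_u\ge\log^{2d}n$. In
the same model we prove $t=\Omega((\log n/\log\log n)^d)$ for every
polylogarithmic $t_u$. Table~\ref{tab:results} collects the results.

\begin{table}[bt]
\begin{center}
\scalebox{0.68}{
\begin{tabular}{l|c|c|c|l}
Setting & Previous lower bound & New lower bound & Upper bound & Source\\
\hline
Semigroup, $\Theta(n)$ extra sums
 & $(\log n\log\log n)^{d-1}$ & $\log^{2d-2}n$ & matching
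 & Thm.~\ref{thm:semigroup}\\
Semigroup, $n^{\Omega(1)}\le S\le n$ extra sums
 & $\frac nS(\log n\log\log n)^{d-1}$ & $\frac nS\log^{2d-2}n$ & matching
 & Thm.~\ref{thm:semigroup}\\
Group, space $O(n)$
 & $\log n/\log\log n$ & $(\log n/\log\log n)^{d-1}$ & $\log^{2d-2}n$
 & Thm.~\ref{thm:group}\\
Group, $n\log^c n$ box sums, $c>d-1$
 & $\log n/\log\log n$ & $(\log n/\log\log n)^{d-1}$ & matching
 & Thm.~\ref{thm:bounded}\\
Group, dynamic, $t_u=\log^c n$, $c\ge 2d$
 & $(\log n/\log\log n)^2$ & $(\log n/\log\log n)^{d}$ & matching
 & Thm.~\ref{thm:dynamic}\\
\end{tabular}}
\end{center}
\caption{Query time for range sums on $n$ points in $d$ dimensions, up to
constant factors. The new group bounds assume integer coefficients of
polylogarithmic magnitude.}
\label{tab:results}
\end{table}

The semigroup proof confines the queries to a sub-box that contains few stored
sums, in the spirit of \cite{Afs19}, and then replaces the covering argument by
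a spectral one. It uses Roth's orthogonal functions \cite{Rot54}, as does
Chazelle's bound for off-line range searching \cite{Cha97}. The passage from
singular values to sparsity is that of Lokam \cite{Lok01}.

The group proof uses a $d$-dimensional form of P\u{a}tra\c{s}cu's butterfly
instances \cite{Pat11}. We show that a structure with fast queries can recover
most input values in many well-spread ways, much like the smooth codes of Katz
and Trevisan \cite{KT00}. Averaging these ways gives very short vectors, and
they force a positive integer determinant to be smaller than one. Determinant
bounds for small coefficients go back to Morgenstern \cite{Mor73}. Our use of
integrality follows L\"uck \cite{Luc94}, and integrality also enters
\cite{GPRW20} through Diophantine approximation.

\section{Arithmetic Models}\label{sec:basics}

Let $\Pe$ be a fixed set of $n$ points in $\Real^d$ with weights $w:\Pe\to G$,
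and let $\Sum(Q)=\sum_{p\in\Pe\cap Q}w(p)$. The {\em dominance query} $q$ is the
box of all $p$ with $p_j\le q_j$ for every $j$. We write
$\chi(q)\in\{0,1\}^{\Pe}$ for the indicator vector of its points. Logarithms are
binary, $n$ is sufficiently large, and hidden constants may depend on $d$.

A {\em group structure} with $m$ {\em cells} over an abelian group $G$ consists
of an arbitrary map $\Phi:G^{\Pe}\to G^m$ and, for every query $Q$, a vector
$a(Q)\in\Z^m$, such that
\[
 a(Q)\cdot\Phi(w)=\Sum(Q)\qquad\text{for all } w.
\]
We may assume that $a(Q)$ depends only on $\Pe\cap Q$. The query {\em reads}
cell $c$ if $a_c(Q)\ne0$. The {\em query time} $t$ is the largest number of
cells read, and the {\em multiplicity} is $\Delta=\max_{c,Q}|a_c(Q)|$. An
algorithm that adds or subtracts $t$ stored values, possibly with repetitions,
has $\Delta\le t$. An algorithm that reuses intermediate results can build
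exponentially large coefficients by doubling, and our group bounds are
generally trivial for it.

A {\em semigroup structure} stores the $n$ weights and $S$ {\em extra sums} of
weights, and answers a query by adding at most $t$ stored values. We require
it to be correct for nonnegative integer weights, as it must be if it is to
work over all commutative semigroups. Giving weight $1$ to one point and $0$ to
the rest shows that a query counts every point of $Q$ once and no other point.
Hence the extra sums are subsets of $\Pe$, which we may take to have at least
two points each. Every $\Pe\cap Q$ is a disjoint union of at most $t$ such
subsets and single points.

For vectors $v_1,\ldots,v_k\in\Real^m$, let $\vol(v_1,\ldots,v_k)$ be the square
root of their Gram determinant. We use the following standard consequences of
Hadamard's inequality and the Cauchy--Binet formula.

\begin{lemma}\label{lem:vol}
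(a) The volume is at most $\prod_i\|v_i\|$, and it does not change when a linear
combination of the other vectors is added to one of them.
(b) Its square is the sum of the squared $k\times k$ minors of the matrix of the
vectors. In particular, independent integer vectors have volume at least $1$.
(c) If $X$ is $k\times m$ and $Y$ is $m\times k$, then $|\det XY|$ is at most the
volume of the rows of $X$ times the volume of the columns of $Y$.
\end{lemma}

\subsection{Canonical Boxes}

Fix a base $b\ge2$. A {\em canonical box} of {\em shape} $i=(i_1,\ldots,i_d)$ is
a subset of $[0,1)^d$ obtained by fixing the first $i_j$ digits of coordinate
$j$, for every $j$. Its {\em level} is $\ell=\sum_j i_j$ and its measure is
$b^{-\ell}$. There are
\[
 K_\ell=\binom{\ell+d-1}{d-1}=\Theta((\ell+1)^{d-1})
\]
shapes of level $\ell$, and $K_\ell\le dK_{\ell-1}$ for $\ell\ge1$. The boxes of
one shape partition the cube. We write $\Rs_\ell$ for the set of all
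$K_\ell b^\ell$ canonical boxes of level $\ell$.

The {\em distance} between two shapes of the same level is
\[
 \delta(i,i')=\sum_j\max(0,i'_j-i_j)=\tfrac12\|i-i'\|_1\ge\|i-i'\|_\infty .
\]
Two boxes of $\Rs_\ell$ with these shapes are disjoint or intersect in a
canonical box of level $\ell+\delta(i,i')$. Unless stated otherwise, a random
query is a dominance query with $q$ uniform in $[0,1)^d$.

\section{Range Sums on Semigroups}\label{sec:semigroup}

In this section $b$ is the least prime with $b\ge\max(d,3)$. A {\em net} is a set
of $n=b^L$ points with exactly one point in each canonical box of level $L$. A
canonical box of level $\ell\le L$ then holds exactly $n/b^\ell$ points, and one
of higher level holds at most one.

Nets exist for every $L$ by Faure's construction \cite{Fau82}. Take one point
for each polynomial $f\in\mathbb{F}_b[X]$ of degree less than $L$, and let the
digits of its $j$-th coordinate be the coefficients of $f$ in increasing powers
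of $X-j$. A box of shape $i$ prescribes $f$ modulo $(X-j)^{i_j}$ for every $j$.
At level $L$ the Chinese remainder theorem leaves exactly one $f$.

We first show that a random query on a net is far from any subspace of small
dimension.

\begin{lemma}\label{lem:tail}
There is a constant $0<\epsilon<1$ with the following property. If $\Pe$ is a net
of $n$ points, $2\le S\le\epsilon n$, and $V\subseteq\Real^{\Pe}$ is a subspace
of dimension at most $S$, then
\[
 \Ex_q\,\dist(\chi(q),V)^2=\Omega\!\left(\frac nS\log^{2d-2}S\right).
\]
\end{lemma}
\begin{proof}
Consider a level $\ell\le L-d$, to be chosen below, and put $K=K_\ell$ and
$r=n/b^\ell$. Divide a canonical interval $I$ into $b$ equal parts, and let
$\psi_I$ be $-1$ on the first part, $+1$ on the last, and $0$ elsewhere. For
$R=I_1\times\cdots\times I_d\in\Rs_\ell$ let
$\psi_R(q)=\prod_j\psi_{I_j}(q_j)$. If two distinct canonical intervals meet,
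one lies within a part of the other, so their functions are orthogonal. Hence
the $\psi_R$ are pairwise orthogonal. Also $\|\psi_R\|^2\le b^{-\ell}$.

Define $u_R=b^\ell\int\psi_R(q)\chi(q)\,dq\in\Real^{\Pe}$. Its entries are
\[
 u_R(p)=\prod_j\frac1{|I_j|}\int_{p_j}^1\psi_{I_j}.
\]
Each factor lies in $[0,1/b]$. It is $0$ if $p_j\notin I_j$, and it is $1/b$ if
$p_j$ is in the second part of $I_j$. The product of the second parts holds
$r/b^d$ points, so $\|u_R\|^2\ge\gamma r$ with $\gamma=b^{-3d}$. The matrix $U$
with rows $u_R$, $R\in\Rs_\ell$, therefore satisfies
\[
 \|U\|_F^2\ge\gamma Kn .
\]

Next we bound the inner products, using
$0\le u_R\cdot u_{R'}\le|\Pe\cap R\cap R'|$. Fix $R$, and let $R'$ range over the
boxes of one shape at distance $\delta$ from the shape of $R$. The numbers
$|\Pe\cap R\cap R'|$ add up to $r$, and each is at most $1+rb^{-\delta}$. At most
$(2\delta+1)^{d-1}$ shapes are at distance $\delta$. Thus
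$\sum_{R'\in\Rs_\ell}(u_R\cdot u_{R'})^2\le r(K+Cr)$ for a constant $C\ge1$, and
\[
 \|U^TU\|_F^2=\|UU^T\|_F^2\le Kn(K+Cr).
\]

Let $\Pi$ be the orthogonal projection onto $V$. By Cauchy--Schwarz,
\[
 \|U\Pi\|_F^2=\operatorname{tr}(U^TU\Pi)\le\sqrt S\,\|U^TU\|_F
 \le Kn\sqrt{\frac Sn+\frac{CS}{Kb^\ell}} .
\]
Put $C'=8C/\gamma^2$ and $\epsilon=1/(C'b^d)$, and choose the least $\ell$ with
$K_\ell b^\ell\ge C'S$. Then $1\le\ell\le L-d$, because $b^{L-d}\ge C'S$. Both
terms under the root are at most $\gamma^2/8$. Hence
$\|U\Pi\|_F^2\le\gamma Kn/2$, and so $\|U(I-\Pi)\|_F^2\ge\gamma Kn/2$.

Bessel's inequality, applied to each coordinate of $(I-\Pi)\chi(q)$, now gives
\[
 \Ex_q\|(I-\Pi)\chi(q)\|^2\ge b^{-\ell}\sum_{R\in\Rs_\ell}\|(I-\Pi)u_R\|^2
 \ge\frac{\gamma}{2}\cdot\frac{K^2n}{Kb^\ell}.
\]
By the minimality of $\ell$ we have $Kb^\ell\le dbC'S$. From
$(db)^\ell\ge Kb^\ell\ge S$ we get $\ell=\Omega(\log S)$, so
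$K=\Omega(\log^{d-1}S)$.
\end{proof}

The lemma cannot be applied directly when there are more sums than points,
since the sums may then span everything. However, a semigroup structure can
only use sums that lie inside the query, and some large sub-box contains few
of them.

\begin{theorem}\label{thm:semigroup}
There is a set of $n$ points in $\Real^d$ on which every semigroup structure for
boxes with $S\ge2$ extra sums has query time
\[
 \Omega\!\left(\frac nS\log^{2d-2}S\right)\ \text{if } S\le n,
 \qquad
 \Omega\!\left(\frac{n^2}{S^2}\log^{2d-2}n\right)\ \text{if } S\ge n .
\]
For $S\le n$, time $O((n/S)\log^{2d-2}n)$ is achievable on every point set. In
particular, the optimal worst-case time for $S=\Theta(n)$ is
$\Theta(\log^{2d-2}n)$.
\end{theorem}
\begin{proof}
Take a net with $n_0=b^L$ points, $n/b<n_0\le n$, and place the other points
outside the unit cube. Our queries lie inside the cube, so these points and the
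sums containing them play no role.

Suppose first that $S\le\epsilon n_0$, and let $V$ be spanned by the indicator
vectors of the extra sums. Every $\chi(q)$ is a vector of $V$ plus at most $t$
distinct unit vectors. Thus $\dist(\chi(q),V)^2\le t$, and
Lemma~\ref{lem:tail} gives the bound.

Now suppose that $\sigma=S/n_0>\epsilon$. It suffices to prove
$t=\Omega(L^{2d-2}/\sigma^2)$. Put $\lambda=\lfloor cL/\sigma^{1/(d-1)}\rfloor$
for a small constant $c>0$, so that $\lambda\le L/2$, and put
$S'=\lfloor\epsilon b^\lambda\rfloor$. If $S'<2$ then $\lambda=O(1)$ and the
claim follows from $t\ge1$. Assume therefore that $S'\ge2$.

An extra sum contains two points $p\ne p'$. Let $e_j$ be the number of leading
digits shared by $p_j$ and $p'_j$. No box of level $L$ contains both points, so
$\sum_je_j<L$. If a box of level $L-\lambda$ and shape $i$ contains the sum, then
$i_j\le e_j$ for all $j$ and $\sum_j(e_j-i_j)<\lambda$. This leaves at most
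$\lambda^{d-1}$ shapes, with one box each. By averaging, some
$X\in\Rs_{L-\lambda}$ contains at most
\[
 \frac{S\lambda^{d-1}}{K_{L-\lambda}\,b^{L-\lambda}}
 =\frac{\sigma\lambda^{d-1}}{K_{L-\lambda}}\,b^\lambda\le\epsilon b^\lambda
\]
extra sums. The last step holds for small $c$, since
$K_{L-\lambda}=\Omega(L^{d-1})$.

After rescaling $X$ to the unit cube, $\Pe\cap X$ is a net of $b^\lambda$ points.
Consider the query boxes that extend from the lowest corner of $X$ to a point
$q\in X$. They are the dominance queries of this net, and they use only the at
most $S'$ extra sums inside $X$. The first case gives
$t=\Omega(\log^{2d-2}S')=\Omega(\lambda^{2d-2})=\Omega(L^{2d-2}/\sigma^2)$.

For the upper bound, which is classical, build a range tree on the first $d-1$
coordinates with its lists sorted by the last. Cut each list into blocks of
$\tau$ points and store the sums of a balanced binary tree over its full
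blocks. This takes $O((n/\tau)\log^{d-1}n)$ sums, which is at most $S$ for some
$\tau=\Theta((n/S)\log^{d-1}n)$. A box splits into $O(\log^{d-1}n)$ list
intervals, and each costs $O(\tau+\log n)=O(\tau)$ additions.
\end{proof}

\paragraph{\bf\em Subtraction with sublinear extra space}
The first case of the proof did not need the sums to lie inside the query. It
therefore applies to group structures that keep the weights in plain form.

\begin{theorem}\label{thm:systematic}
Let $\Pe$ be a net of $n$ points. Every group structure over $\Z$ for dominance
queries that stores the $n$ weights and $S$ other values,
$2\le S\le\epsilon n$, satisfies $t\Delta^2=\Omega((n/S)\log^{2d-2}S)$.
\end{theorem}
\begin{proof}
For each of the $S$ other cells, list its contents on the $n$ unit weight
functions. Let $V$ be spanned by these $S$ vectors. Correctness on those inputs
says that $\chi(q)$ is a vector of $V$ plus a vector with at most $t$ nonzero
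entries, each of magnitude at most $\Delta$. Now apply Lemma~\ref{lem:tail}.
\end{proof}

For example, a wavelet tree that keeps every $\tau$-th partial sum, as in
\cite{NNR13}, stores $O((n/\tau)\log n)$ sums and combines $O(\tau\log n)$
values per query. For $\tau$ between a large multiple of $\log n$ and $\sqrt n$,
no other choice of that many sums does asymptotically better with constant
multiplicity.

\section{Range Sums on Groups}\label{sec:group}

We now allow $sn$ cells with arbitrary contents. From here on the base is
$b=2$, and $N_\ell=K_\ell2^\ell$ is the number of boxes in $\Rs_\ell$.

\subsection{The Point Set}

For a canonical box $R$ of shape $i$, let $R^+$ be its sub-box in which digit
$i_j+1$ of coordinate $j$ equals $1$, for every $j$. Let $L$ be the largest
integer with $2^{d+1}N_L\le n$, so that $N_L=\Theta(n)$ and $L=\Theta(\log n)$.
The set $\Pe^*$ consists of the corners of all the boxes $R^+$ with
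$R\in\Rs_\ell$ and $\ell\le L$. There are at most $2^{d+1}N_L$ corners, and we
pad the set to $n$ points with points whose weight will always be zero.

Fix a level $\ell\le L$ and write $K=K_\ell$ and $N=N_\ell$. The indicator
function of a box $\prod_j[\alpha_j,\beta_j)$ is
$\prod_j([\alpha_j\le q_j]-[\beta_j\le q_j])$. Given values
$x\in G^{\Rs_\ell}$, add $\pm x_R$ to the weight of each corner of $R^+$, with
the sign that the corner has in the expansion of this product. Call the
resulting weights $w_x$, and put $y(x)=\Phi(w_x)$. A structure for dominance
queries then satisfies
\begin{equation}\label{eq:stab}
 a(q)\cdot y(x)=\sum_{R\in\Rs_\ell:\ q\in R^+}x_R .
\end{equation}
This identity is all that we will use about its correctness.

Let $R\in\Rs_\ell$ have shape $i$, and let $q\in R$. For
$J\subseteq\{1,\ldots,d\}$, obtain $q^J\in R$ from $q$ by setting digit $i_j+1$
of coordinate $j$ to $0$ if $j\in J$ and to $1$ otherwise. If $q$ is uniform in
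$R$ and $J$ is uniform, then $q^J$ is uniform in $R$. Define
\[
 z(R,q)=\sum_J(-1)^{|J|}a(q^J)\in\Z^m,\qquad \Gamma=2^{d+1}t\Delta .
\]
Note that $\|z(R,q)\|_1\le\Gamma/2$.

\begin{lemma}\label{lem:decode}
For all $R\in\Rs_\ell$, $q\in R$ and $x$, we have $z(R,q)\cdot y(x)=x_R$.
\end{lemma}
\begin{proof}
By Eq.~(\ref{eq:stab}), the coefficient of $x_{R'}$ is
$\sum_J(-1)^{|J|}[q^J\in R'^+]$. If $R'$ has shape $i$, then $q^J\in R'^+$
exactly when $R'=R$ and $J=\emptyset$. If $R'$ has another shape $i'$, then
$i'_j<i_j$ for some $j$, because the levels are equal. Membership in $R'^+$
depends only on the first $i'_j+1\le i_j$ digits of coordinate $j$, so the terms
cancel in pairs.
\end{proof}

\subsection{Short Decoding Vectors}

Lemma~\ref{lem:decode} gives many ways to decode $x_R$. We show that, if queries
are fast, their average is a very short vector once a few cells are ignored.

Let $f_c$ be the probability that a random query reads cell $c$, so that
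$\sum_cf_c\le t$. Let $h$ be an integer with
\begin{equation}\label{eq:h}
 2^h\ge\max(K,\ m/2^\ell,\ 2^{d+3}t).
\end{equation}
A cell is {\em heavy} if $f_c>2^{h-\ell}$, and {\em light} otherwise. There are
at most $t2^{\ell-h}\le N/8$ heavy cells. Put
\[
 \mu(\ell,h)=\sum_{c:\ 2^{-h-\ell}\le f_c\le 2^{h-\ell}}f_c\ \le\ t,
 \qquad c_0=2^{-d-3}8^{1-d}.
\]

\begin{lemma}\label{lem:spread}
Suppose that (\ref{eq:h}) holds and $\mu(\ell,h)\le c_0K/h^{d-1}$. Then at least
$N/2$ boxes $R\in\Rs_\ell$, which we call good, have the following property.
Some convex combination of the vectors $z(R,q)$, $q\in R$, with its heavy
coordinates set to zero, is a vector $\bar z_R$ of length at most
$\Gamma2^{-h/2}$.
\end{lemma}
\begin{proof}
Say that $c$ is {\em popular} in $R$ if a uniform $q\in R$ reads $c$ with
probability at least $2^{-h}$. Such a box contributes at least $2^{-h-\ell}$ to
$f_c$. Hence a light cell that is popular somewhere is counted in
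$\mu(\ell,h)$. It is popular in at most $2^{2h}$ boxes of each shape, and so in
at most $2^{3h}$ boxes in all.

Call $q$ {\em exceptional} if it lies in two boxes, with shapes at distance at
least $8h$, in which the same light cell is popular. Two such boxes intersect in
measure at most $2^{-\ell-8h}$. Thus a random query is exceptional with
probability at most
\[
 m\cdot2^{6h}\cdot2^{-\ell-8h}\le2^{-h}\le2^{-d-3}.
\]
If $q$ is not exceptional, then each light cell is popular in at most
$(8h)^{d-1}$ of the $K$ boxes that contain $q$. Indeed, their shapes differ by
less than $8h$ in every entry, and $d-1$ entries determine a shape.

Call a pair $(R,q)$ with $q\in R$ {\em marked} if $q$ reads a light cell that is
popular in $R$. Choosing $R$ uniformly and then $q$ uniformly in $R$ is the same
as choosing $q$ and the shape uniformly and independently. A random pair is
therefore marked with probability at most
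\[
 2^{-d-3}+\mu(\ell,h)\,(8h)^{d-1}/K\le2^{-d-2}.
\]
Call $(R,q)$ {\em clean} if none of the $2^d$ pairs $(R,q^J)$ is marked. A random
pair fails to be clean with probability at most $1/4$. By Markov's inequality,
for at least $N/2$ boxes $R$ a uniform $q\in R$ gives a clean pair with
probability at least $1/2$. These are the good boxes.

For a good $R$, take the mean of $z(R,q)$ conditioned on $(R,q)$ being clean, and
set its heavy coordinates to zero to obtain $\bar z_R$. A light cell that is
popular in $R$ has coordinate zero. Any other light cell is read by fewer than
$2^{d-h}$ of the queries $q^J$ on average, and the conditioning at most doubles
this number. Hence $\|\bar z_R\|_\infty\le2^{d+1-h}\Delta\le\Gamma2^{-h}$. Since
$\|\bar z_R\|_1\le\Gamma$, we get $\|\bar z_R\|^2\le\Gamma^22^{-h}$.
\end{proof}

\subsection{Linear Space}

Short decoding vectors are not contradictory by themselves, because the cells
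might hold huge multiples of the weights. The next proof shows that few cells
and small integer coefficients cannot support this.

\begin{theorem}\label{thm:group}
Every group structure over $\Z$ for dominance queries on $\Pe^*$, with at most
$sn$ cells ($s\ge1$) and multiplicity $\Delta$, has query time
\[
 t=\Omega\!\left(\left(\frac{\log n}{s\log(\Delta\log n)}\right)^{d-1}\right).
\]
\end{theorem}
\begin{proof}
Take $\ell=L$, so that $m=O(sN)$. We may assume $t\le K$, as otherwise we are
done. Then $\log\Gamma=O(\log(\Delta\log n))$. Choose an integer
$h=O(s\log(\Delta\log n))$ that satisfies (\ref{eq:h}) and
\begin{equation}\label{eq:hbig}
 h>8(m/N)\log\Gamma .
\end{equation}
We claim that $t>c_0K/h^{d-1}$, which proves the theorem. Suppose otherwise.
Then Lemma~\ref{lem:spread} applies.

A {\em relation} is a vector $z(R,q)-z(R,q')$ with $q,q'\in R$. It is an integer
vector of length at most $\Gamma$, and by Lemma~\ref{lem:decode} its product with
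every $y(x)$ is zero. Let $V\subseteq\Real^m$ be the span of the relations. For
every $R$ fix a point $q_R\in R$ and put $z_R=z(R,q_R)$.

The $N$ vectors $z_R$ are independent modulo $V$. To see this, let $x$ be $1$ at
$R$ and $0$ elsewhere. Then $y(x)$ has product $1$ with $z_R$, and it is
orthogonal to $V$ and to all the other $z_{R'}$. We need only a weaker fact:
\begin{equation}\label{eq:rank}
 \text{the vectors $z_R$ have rank at least $7N/8$ modulo $V$.}
\end{equation}

Let $V'$ be spanned by $V$ and the unit vectors of the heavy cells. Choose a
basis of $V'$ that consists of relations and unit vectors. By (\ref{eq:rank}),
the vectors $z_R$ of the good boxes have rank $k\ge N/2-N/8-N/8=N/4$ modulo $V'$.
Append to the basis $k$ of them that are independent modulo $V'$. We obtain at
most $m$ independent integer vectors, whose volume is at least $1$ by
Lemma~\ref{lem:vol}(b).

A convex combination of the vectors $z(R,q)$ differs from $z_R$ by an element of
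$V$, so $\bar z_R-z_R\in V'$. By Lemma~\ref{lem:vol}(a), replacing each appended
$z_R$ by $\bar z_R$ does not change the volume. After the replacement all the
vectors have length at most $\Gamma$, and $k$ of them have length at most
$\Gamma2^{-h/2}$. Therefore
\[
 1\le\Gamma^m\,2^{-hk/2}\le\Gamma^m\,2^{-hN/8},
\]
which contradicts (\ref{eq:hbig}).
\end{proof}

If a query is a signed sum of $t$ stored values, repetitions included, then
$\Delta\le t$. Either $t\ge\log^{d-1}n$ or $\Delta$ is polylogarithmic, so linear
space always gives $t=\Omega((\log n/\log\log n)^{d-1})$. Even with space
$n\log^{1-\eta}n$, for a constant $0<\eta<1$, the time is at least
$(\log n)^{\eta(d-1)-o(1)}$.

\paragraph{\bf\em Finite groups}
A structure designed for one finite group may rely on identities that fail over
the integers. Unless the group is very small, this affects only a small part of
the input.

\begin{theorem}\label{thm:finite}
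There is a constant $C$ such that Theorem~\ref{thm:group} holds over every
abelian group with an element of order at least $(\Delta\log n)^{Cs}$, or of
infinite order.
\end{theorem}
\begin{proof}
The group was used only to establish (\ref{eq:rank}). Let $g$ be an element of
order $\omega$ as in the statement. We still assume $t\le K$, so a large enough
$C$ ensures $\omega\ge\Gamma^{8m/N}$.

Let $\Lambda$ be the lattice generated by the relations. It contains a basis of
$V$ that consists of relations, and this basis has volume at most $\Gamma^m$. A
basis of the lattice $V\cap\Z^m$ has volume at least $1$. Thus the quotient
$(V\cap\Z^m)/\Lambda$ has at most $\Gamma^m$ elements.

Let $H=\{u\in\Z^{\Rs_\ell}:\sum_Ru_Rz_R\in V\}$, and let $\rho$ be the rank of
this lattice. The $z_R$ have rank $N-\rho$ modulo $V$. Map $H$ to the quotient
above by $u\mapsto\sum_Ru_Rz_R$. If $u$ is in the kernel, then
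Lemma~\ref{lem:decode} gives $\sum_Ru_Rx_R=0$ for all $x$, and so $u_Rg=0$ for
every $R$.

If $\omega$ is infinite, the map is injective and $\rho=0$. Otherwise the kernel
lies in $H\cap\omega\Z^{\Rs_\ell}=\omega H$, so the image has at least
$\omega^\rho$ elements. Hence $\omega^\rho\le\Gamma^m$ and $\rho\le N/8$.
\end{proof}

In particular the bound holds for machine words of at least $\log n$ bits under
wrap-around addition. Indeed, if $(\Delta\log n)^{Cs}>n$ then the bound is only
a constant.

\section{Larger Space}\label{sec:larger}

The linear dependence on $s$ came from our lack of control over the stored
values. Call a structure over $\Z$ {\em $\kappa$-bounded}, for $\kappa\ge1$, if
$\Phi(w)=Bw$ for a matrix $B$ whose $k\times k$ minors have magnitude at most
$\kappa^k$, for every $k$.

Structures that store sums over boxes are $O(\log^dn)$-bounded. In rank space,
every box is a disjoint union of $O(\log^dn)$ dyadic boxes, and every point lies
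in $O(\log^dn)$ dyadic boxes. Thus $B=XY$ for 0/1 matrices with $O(\log^dn)$ ones
in each row of $X$ and each column of $Y$, and Lemma~\ref{lem:vol} bounds the
minors. In the same way $\kappa$ is polylogarithmic when each cell is a signed
sum of polylogarithmically many box sums.

\begin{lemma}\label{lem:bounded}
Consider a $\kappa$-bounded structure that satisfies Eq.~(\ref{eq:stab}) at level
$\ell$. If (\ref{eq:h}) holds and
$2^h>11\cdot2^{2d+8}\,\Gamma^2\kappa^2m/N$, then $\mu(\ell,h)>c_0K/h^{d-1}$.
\end{lemma}
\begin{proof}
Suppose otherwise, and apply Lemma~\ref{lem:spread}. Restrict $x$ to be supported
on the good boxes and write $y(x)=B'x$. Each column of $B'$ is a signed sum of
$2^d$ columns of $B$. By multilinearity, the $k\times k$ minors of $B'$ have
magnitude at most $(2^d\kappa)^k$.

Let $Z$ have rows $\bar z_R$, for the good boxes $R$, and put $T=ZB'$. This is a
square matrix of order at most $N$. Lemma~\ref{lem:decode} extends to real $x$ by
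linearity, so $Tx=x$ whenever $B'x$ vanishes on the heavy cells. Such $x$ form a
subspace of dimension at least $3N/8$. Hence $T$ has at least
$k=\lceil N/4\rceil$ singular values that are at least $1$.

The sum of the squared $k\times k$ minors of $T$ is the $k$-th elementary
symmetric function of its squared singular values, so it is at least $1$. There
are at most $4^N$ such minors, and one of them has magnitude at least
$2^{-N}\ge16^{-k}$. On the other hand, by Lemma~\ref{lem:vol} every one has
magnitude at most
\[
 (\Gamma2^{-h/2})^k\binom mk^{1/2}(2^d\kappa)^k
 \le\left(\Gamma2^{-h/2}\cdot2^d\kappa\sqrt{11m/N}\right)^k .
\]
The two bounds contradict the hypothesis on $h$.
\end{proof}

\begin{theorem}\label{thm:bounded}
Every $\kappa$-bounded structure for dominance queries on $\Pe^*$, with at most
$sn$ cells ($s\ge1$) and multiplicity $\Delta$, has query time
\[
 t=\Omega\!\left(\left(\frac{\log n}{\log(s\kappa\Delta\log n)}\right)^{d-1}\right).
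\]
\end{theorem}
\begin{proof}
Take $\ell=L$ and assume $t\le K$. The conditions of Lemma~\ref{lem:bounded} hold
for some $h=O(\log(s\kappa\Delta\log n))$, and $t\ge\mu(L,h)$.
\end{proof}

Range trees of fan-out $\beta$ store $O(n(\beta\log_\beta n)^{d-1})$ box sums and
answer dominance queries in time $O(\log_\beta^{d-1}n)$ (see \cite{Cha90}). So
for $\log^cn\le s\le n$, with $c>d-1$, the optimal time for structures that add
and subtract box sums is $\Theta((\log n/\log s)^{d-1})$. Subtraction gains
at most a constant factor for these queries.

\subsection{Dynamism}

In an {\em oblivious} dynamic structure \cite{Fre82,Lar14} the points are fixed,
$\Phi(w)=Bw$ for an integer matrix $B$, and an update changes one weight. The
update time $t_u$ is the largest number of nonzero entries in a column of $B$.
The multiplicity $\Delta$ now also bounds the entries of $B$, and the space is
unrestricted. We gain one more factor by applying Lemma~\ref{lem:bounded} at
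many levels.

\begin{theorem}\label{thm:dynamic}
Every oblivious dynamic structure for dominance queries on $\Pe^*$, with update
time $t_u$ and multiplicity $\Delta$, has query time
\[
 t=\Omega\!\left(\left(\frac{\log n}{\log(t_u\Delta\log n)}\right)^{d}\right).
\]
\end{theorem}
\begin{proof}
We may assume $t\le L^d$. Let $h=\lceil C\log(t_u\Delta\log n)\rceil$ for a large
constant $C$. We may also assume $h\le L$, as otherwise the bound is trivial. By
Hadamard's inequality the structure is $(t_u\Delta)$-bounded.

Fix a level $\ell$ with $L/2\le\ell\le L$. The weights $w_x$ of this level are
supported on at most $2^dN_\ell$ points, so at most $2^dt_uN_\ell$ cells can be
nonzero on them. Discard the other cells. This preserves Eq.~(\ref{eq:stab}) and
the frequencies $f_c$ of the remaining cells, and Lemma~\ref{lem:bounded} applies
to the reduced structure. Hence, also in the original structure,
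$\mu(\ell,h)=\Omega((L/h)^{d-1})$.

Levels more than $2h$ apart count disjoint sets of cells. Summing over
$\Omega(L/h)$ such levels gives $t\ge\sum_cf_c=\Omega((L/h)^d)$.
\end{proof}

Trees of fan-out $\beta$ on all $d$ coordinates achieve
$t_u=O((\beta\log_\beta n)^d)$ and $t=O(\log_\beta^dn)$ with $\Delta=1$. The
theorem is therefore tight for $\log^cn\le t_u\le n$, with $c>d$, and
polylogarithmic multiplicity.

\section{Conclusions}

With linear space, orthogonal range sums cost $\Theta(\log^{2d-2}n)$ operations
when only additions are allowed, so sampling the partial sums of a range tree
cannot be improved. When subtractions are allowed they cost
$\Omega((\log n/\log\log n)^{d-1})$, so the exponent still grows linearly with
the dimension.

For groups and linear space, the exponent remains undetermined between $d-1$ and
$2d-2$. In the plane Theorem~\ref{thm:group} does not improve on \cite{Pat07}.
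Theorem~\ref{thm:systematic} reaches $2d-2$, but only when the weights are kept
in plain form with at most $\epsilon n$ other values. We also do not know whether
Theorem~\ref{thm:bounded} holds for $n\,\mathrm{polylog}(n)$ arbitrary stored
values.

For semigroups with $sn$ extra sums, our lower bound decreases as $1/s^2$ while
the upper bound decreases as $1/s$, which leaves a gap for superlinear space.
Our argument uses the fact that no point is counted twice, so it does not apply
to minima and maxima.

Finally, all our bounds concern arithmetic on the weights. Proving them in the
cell-probe model would give the first super-logarithmic lower bound for an
explicit static problem with polynomially many queries and arbitrary linear
space.

\begin{thebibliography}{99}

\bibitem{Afs19} P.~Afshani. A new lower bound for semigroup orthogonal range
searching. In {\em Proc. SoCG}, 2019. arXiv:1903.07967.

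\bibitem{Ben80} J.~L. Bentley. Multidimensional divide-and-conquer.
{\em Commun. ACM}, 23(4):214--229, 1980.

\bibitem{Cha88} B.~Chazelle. A functional approach to data structures and its
use in multidimensional searching. {\em SIAM J. Comput.}, 17(3):427--462, 1988.

\bibitem{Cha90} B.~Chazelle. Lower bounds for orthogonal range searching: II.
The arithmetic model. {\em J. ACM}, 37(3):439--463, 1990.

\bibitem{Cha97} B.~Chazelle. Lower bounds for off-line range searching.
{\em Discrete Comput. Geom.}, 17(1):53--65, 1997.

\bibitem{DGW19} Z.~Dvir, A.~Golovnev, and O.~Weinstein. Static data structure
lower bounds imply rigidity. In {\em Proc. STOC}, 2019. arXiv:1811.02725.

\bibitem{Fau82} H.~Faure. Discr\'epance de suites associ\'ees \`a un syst\`eme
de num\'eration (en dimension $s$). {\em Acta Arith.}, 41:337--351, 1982.

\bibitem{Fre82} M.~L. Fredman. The complexity of maintaining an array and
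computing its partial sums. {\em J. ACM}, 29(1):250--260, 1982.

\bibitem{GPRW20} A.~Golovnev, G.~Posobin, O.~Regev, and O.~Weinstein. Polynomial
data structure lower bounds in the group model. In {\em Proc. FOCS}, pages
740--751, 2020.

\bibitem{KT00} J.~Katz and L.~Trevisan. On the efficiency of local decoding
procedures for error-correcting codes. In {\em Proc. STOC}, pages 80--86, 2000.

\bibitem{Lar14} K.~G. Larsen. On range searching in the group model and
combinatorial discrepancy. {\em SIAM J. Comput.}, 43(2):673--686, 2014.

\bibitem{Lok01} S.~V. Lokam. Spectral methods for matrix rigidity with
applications to size-depth trade-offs and communication complexity.
{\em J. Comput. Syst. Sci.}, 63(3):449--473, 2001.

\bibitem{Luc94} W.~L\"uck. Approximating $L^2$-invariants by their
finite-dimensional analogues. {\em Geom. Funct. Anal.}, 4(4):455--481, 1994.

\bibitem{MNT20} J.~Matou\v{s}ek, A.~Nikolov, and K.~Talwar. Factorization norms
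and hereditary discrepancy. {\em Int. Math. Res. Not.}, 2020(3):751--780, 2020.

\bibitem{Mor73} J.~Morgenstern. Note on a lower bound on the linear complexity
of the fast Fourier transform. {\em J. ACM}, 20(2):305--306, 1973.

\bibitem{NNR13} G.~Navarro, Y.~Nekrich, and L.~M.~S. Russo. Space-efficient
data-analysis queries on grids. {\em Theor. Comput. Sci.}, 482:60--72, 2013.

\bibitem{Nik17} A.~Nikolov. Tighter bounds for the discrepancy of boxes and
polytopes. arXiv:1701.05532, 2017.

\bibitem{Pat07} M.~P\u{a}tra\c{s}cu. Lower bounds for 2-dimensional range
counting. In {\em Proc. STOC}, pages 40--46, 2007.

\bibitem{Pat11} M.~P\u{a}tra\c{s}cu. Unifying the landscape of cell-probe lower
bounds. {\em SIAM J. Comput.}, 40(3):827--847, 2011.

\bibitem{Rot54} K.~F. Roth. On irregularities of distribution.
{\em Mathematika}, 1:73--79, 1954.

\bibitem{Yao82} A.~C. Yao. Space-time tradeoff for answering range queries. In
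{\em Proc. STOC}, pages 128--136, 1982.

\end{thebibliography}

\end{document}
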